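\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Rational points on convex hypersurfaces]{Rational points on convex hypersurfaces and affine surface area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^d$ be an arbitrary convex body, and let $N_K(Q)$ count its rational extreme points of denominator at most $Q$. We prove the sharp bound $\limsup N_K(Q)/Q^{d-1}\le c_d\,\Omega(K)$, where $\Omega$ is affine surface area and $c_d$ is the supremum of the corresponding constants for rational ellipsoids. No smoothness is assumed. In the plane $c_2=18^{1/3}/\pi^2$, the constant of the parabola $y=6x^2$. In all but finitely many dimensions, $c_d$ is the constant of a paraboloid over a root lattice.

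We also show that equality holds for a dense set of positively curved $C^2$ hypersurfaces, each of which meets every algebraic hypersurface in a null set.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$ be a convex body, $d\ge2$. The \textbf{denominator} of $x\in\mathbb{Q}^d$ is the least integer $q\ge1$ with $qx\in\Z^d$. Write $N_K(Q)$ for the number of rational extreme points of $K$ with denominator at most $Q$. If $K$ is strictly convex, every boundary point is extreme, so we are counting rational points on $\partial K$.

For a single denominator the problem is classical. Jarn\'ik \cite{Ja} for $d=2$, and Andrews \cite{An} in general, showed that a bounded strictly convex hypersurface contains $O(q^{d(d-1)/(d+1)})$ points of $q^{-1}\Z^d$. In the plane, if the curve may vary with $q$ inside a given convex set, the optimal constant is expressed through affine length \cite{BP}. A fixed curve contains only $o(q^{2/3})$ such points, as Petrov \cite{Pe1} proved when he disproved the existence of a universal Jarn\'ik curve.

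When all denominators up to $Q$ are allowed, Petrov \cite{Pe2} proved that $N_K(Q)=O(Q)$ for strictly convex $K\subset\R^2$; see also \cite{GPRS}. For strictly convex bodies in dimension $d\ge3$ he showed that $\liminf q^{2-d}\,\#(\partial K\cap q^{-1}\Z^d)<\infty$. For sufficiently smooth hypersurfaces with nonvanishing curvature, Huang \cite{Hu} obtained the bound $O(Q^{d-1+\epsilon})$, and certain flat or rough hypersurfaces are treated in \cite{ST}. This time a fixed hypersurface can reach the maximal order, since an isotropic rational ellipsoid has $N_K(Q)\asymp Q^{d-1}$. The counterpart of the universal curve problem is therefore a problem about the constant.

\begin{question}\label{q1}
How large can $\limsup_{Q\to\infty}N_K(Q)/Q^{d-1}$ be for a fixed convex body $K$?
\end{question}

A compact transcendental analytic arc has only $O(Q^\epsilon)$ rational points of denominator at most $Q$ \cite{Pi}. This suggests an inverse problem.

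\begin{question}\label{q2}
If this upper limit is positive, must $\partial K$ share a set of positive measure with a quadric?
\end{question}

To our knowledge neither question has been answered in any dimension. We show that quadrics determine the answer to Question \ref{q1}, although the answer to Question \ref{q2} is negative.

\subsection{Notations}
Put $m=d-1$ and $n=d+1$. We write $|\cdot|$ for Euclidean norm and for Lebesgue measure, $b_k$ for the volume of the unit ball of $\R^k$, and $E^\rho$ for the open $\rho$-neighborhood of a set $E$. The symbol $\avg$ denotes a Lebesgue average.

By Alexandrov's theorem $\partial K$ has a Gauss curvature almost everywhere. The \textbf{affine surface measure} $\Omega_K$ is surface measure weighted by the $n$-th root of this curvature, and $\Omega(K)$ is its total mass \cite[\S10.5]{Sc}. On the graph of a convex function $f$ it equals $(\det D^2f)^{1/n}dx$.

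By a \textbf{form} we mean a quadratic form $F$ in $n$ variables, of signature $(d,1)$, whose coefficients are coprime integers. Let $D(F)$ be the absolute value of its Hessian determinant. Put
\begin{gather*}
\sigma_p(F)=\lim_{k\to\infty}p^{-kd}\,\#\{v\bmod p^k:F(v)\equiv0\bmod p^k\},\\
\mathfrak S(F)=\epsilon_d\prod_p(1-p^{-m})\sigma_p(F).
\end{gather*}
Here $\epsilon_2=1/2$, $\epsilon_d=1$ for $d\ge3$, and the primes are taken in increasing order. Define
\[
\kappa(F)=\frac{\mathfrak S(F)}{m\,D(F)^{1/n}},\qquad c_d=\sup_F\kappa(F).
\]
As recalled in Section \ref{s:red}, the quadric $F(1,x)=0$ carries asymptotically $\kappa(F)Q^m$ rational points of denominator at most $Q$ per unit of affine surface area.

Let $X=SL_n(\R)/SL_n(\Z)$ be the space of unimodular lattices, and let $\Lambda_\prim$ be the set of primitive vectors of $\Lambda\in X$. For $(q,z,w)\in\R\times\R^m\times\R$, $T>0$ and $s\in\R^m$, set
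\begin{gather*}
F_0(q,z,w)=\tfrac12|z|^2-qw,\qquad a_T(q,z,w)=(q/T,\,z,\,Tw),\\
u(s)(q,z,w)=(q,\ z+qs,\ w+s\cdot z+\tfrac12q|s|^2).
\end{gather*}
The maps $a_T$ and $u(s)$ preserve $F_0$, and $a_Tu(s)a_T^{-1}=u(Ts)$. Let $U=u(\R^m)$. Lastly, put
\[
W_R=\{q(1,s,\tfrac12|s|^2):0\le q\le1,\ |s|\le R\},\qquad Z_R(\Lambda)=\#(\Lambda_\prim\cap W_R).
\]

\subsection{Main results}
Let $\mu_Q$ be the measure that gives mass $Q^{-m}$ to each point counted by $N_K(Q)$.

\begin{theorem}\label{t:main}
The constant $c_d$ is finite. For every convex body $K\subset\R^d$, each weak* limit $\mu$ of $\mu_Q$ as $Q\to\infty$ satisfies $\mu\le c_d\,\Omega_K$. In particular,
\begin{equation}\label{e:main}
\limsup_{Q\to\infty}\frac{N_K(Q)}{Q^{d-1}}\le c_d\,\Omega(K).
\end{equation}
The constant cannot be lowered, even if $K$ is restricted to rational ellipsoids.
\end{theorem}

Next we evaluate $c_d$. Write $m=8k+j$ with $0\le j\le7$. Take the orthogonal sum of $k$ copies of $E_8$ with
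\[
0,\ A_1,\ A_2,\ A_3,\ D_4,\ D_5,\ E_6,\ E_7\qquad\text{for }j=0,\dots,7\text{ respectively}.
\]
Let $P_m(z)$ be half the squared norm on this lattice, written in an integral basis, and put $F_*=P_m(z)-qw$. The corresponding quadric is the paraboloid $y=P_m(x)$.

\begin{theorem}\label{t:const}
\begin{enumerate}
\item We have $c_2=\kappa(6z^2-qw)=18^{1/3}/\pi^2=0.2655\ldots$
\item For $d\ge8$,
\[
(d-1)c_d\le
\begin{cases}
\dfrac{\zeta(\frac{d-1}2)}{\zeta(\frac{d+1}2)\,\zeta(d-1)}&\text{if $d$ is odd},\\[3mm]
\dfrac{2^{-1/(d+1)}}{\zeta(d)}&\text{if $d$ is even}.
\end{cases}
\]
If moreover $d\equiv0,1,2\pmod 8$, then equality holds and $c_d=\kappa(F_*)$.
\item For all sufficiently large $d$, we have $c_d=\kappa(F_*)$.
\end{enumerate}
\end{theorem}

For comparison, the unit circle has $\kappa=0.2026\ldots$ and the parabola $y=x^2$ has $\kappa=0.2412\ldots$

\begin{corollary}\label{c:area}
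Every planar convex body $K$ satisfies
\[
\limsup_{Q\to\infty}N_K(Q)/Q\le\big(144\,|K|/\pi^4\big)^{1/3},
\]
with equality for the ellipse $6x^2+y^2\le y$.
\end{corollary}

Our last result answers Question \ref{q2}.

\begin{theorem}\label{t:flex}
Every smooth closed convex hypersurface of positive curvature can be approximated in the $C^2$ topology by positively curved $C^2$ hypersurfaces $\partial K$ with the following two properties. Equality holds in \eqref{e:main}, and $\partial K$ meets every algebraic hypersurface in a set of surface measure zero.
\end{theorem}

\begin{remark}
Theorems \ref{t:main} and \ref{t:flex} hold for every $d\ge2$. Theorem \ref{t:const} leaves finitely many dimensions, including $3\le d\le7$, in which we do not evaluate the supremum defining $c_d$.
\end{remark}

\subsection{Ingredients of the proof}
At a point of positive curvature, we rescale the hypersurface so that it becomes close to the standard paraboloid. Nearby rational points then become vectors of a unimodular lattice lying close to the cone $F_0=0$. Lattices of this kind are used for smooth manifolds in \cite{El,Be}.

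As the base point moves, the lattice moves approximately along $U$. Limit distributions are therefore $U$-invariant, a phenomenon exploited for curves by Shah \cite{Sh}. To prevent escape of mass we use the height function of Eskin, Margulis and Mozes \cite{EMM}. We iterate its contraction inequality over nested cubes, as is done for unipotent orbits in \cite{Shi} and for $C^1$ submanifolds in \cite{FSU,Zh}. Invariance then shows that only lattices on which $F_0$ is proportional to a rational form contribute to the count.

The remaining points are controlled by an affinely invariant bound for lattice cones, in the spirit of \cite{An,KS,Pe2}.

\subsection{Overview}
Section \ref{s:red} reduces Theorem \ref{t:main} to two propositions. The first is proved in Section \ref{s:cones}. Sections \ref{s:height} and \ref{s:inv} study the limit distributions of lattices, and Section \ref{s:proof} proves the second proposition. Theorem \ref{t:const} is proved in Section \ref{s:const}, and Theorem \ref{t:flex} in Section \ref{s:flex}.

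\section{Reductions and proof of Theorem \ref{t:main}}\label{s:red}

We need Manin's conjecture with equidistribution for quadrics. It follows from \cite{FMT,Pey}; see \cite{HB} for a treatment by the circle method.

\begin{theorem}\label{t:quadric}
Let $F$ be a form, and let $\omega_F=dv/dF$ be the Leray measure on the real cone $F=0$. Intersect the cone with an affine hyperplane avoiding $0$, and let $E$ be a compact subset of this section with null relative boundary. Put $W=\{tv:0\le t\le1,\ v\in E\}$. Then, as $L\to\infty$,
\[
\#(\Z^n_\prim\cap LW)=\big(\mathfrak S(F)\,\omega_F(W)+o(1)\big)L^m.
\]
\end{theorem}

Suppose that $v(x)=(1,x,f(x))$ lies on the cone, with $f$ smooth and convex. Let $b(x)$ be the last partial derivative of $F$ at $v(x)$. In the coordinates $qv(x)$ we have $\omega_F=q^{m-1}dq\,dx/|b|$. Computing the Hessian of $F$ in the unimodular basis $v,\partial_1v,\dots,\partial_mv,(0,0,1)$ gives $D(F)=|b|^n\det D^2f$. Hence the number of rational points of denominator at most $Q$ on the graph over a closed ball $B$ is
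\begin{equation}\label{e:graph}
\Big(\kappa(F)\int_B(\det D^2f)^{1/n}dx+o(1)\Big)Q^m .
\end{equation}
Likewise $N_K(Q)=(\kappa(F)\Omega(K)+o(1))Q^m$ when $K=\{F(1,x)\le0\}$ is an ellipsoid.

For an integer $D\ge1$, let $X_D$ be the set of $\Lambda\in X$ such that $D^{1/n}F_0$, written in a basis of $\Lambda$, is a form. These sets are disjoint and invariant under $U$ and $a_T$. Their union consists of the lattices on which $F_0$ is proportional to a rational form. By Theorem \ref{t:quadric},
\begin{equation}\label{e:XD}
\lim_{L\to\infty}L^{-m}\#(\Lambda_\prim\cap LW_R)\le c_d\,b_mR^m\qquad(\Lambda\in X_D).
\end{equation}

Now let $K$ be any convex body. At each boundary point, some primitive integer vector points into the interior of $K$. The group $GL_d(\Z)$ preserves denominators and affine surface measure. After applying a suitable element, a neighborhood of the point in $\partial K$ is therefore the graph of a convex function $f$ on an open convex set $V\subset\R^m$. In such a chart we regard $\mu_Q$, $\mu$ and $\Omega_K$ as measures on $V$.

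At almost every $x\in V$ there is an expansion
\begin{equation}\label{e:taylor}
f(y)=f(x)+\nabla f(x)\cdot(y-x)+\tfrac12(y-x)\cdot A(x)(y-x)+o(|y-x|^2).
\end{equation}
Let $V_+$ be the set of points where this holds with $A(x)$ positive definite. Call a compact set $G\subset V_+$ \textbf{admissible} if \eqref{e:taylor} holds uniformly for $x\in G$, the functions $\nabla f$ and $A$ are continuous on $G$, and every ball centered in $G$ meets $G$ in positive measure.

\begin{proposition}\label{p:ac}
We have $\limsup N_K(Q)/Q^m\ll_d|K|^{m/n}$. In every chart, each weak* limit $\mu$ of $\mu_Q$ is absolutely continuous and satisfies $\mu(V\setminus V_+)=0$.
\end{proposition}

\begin{proposition}\label{p:key}
Each weak* limit $\mu$ satisfies $\mu(G)\le c_d\,\Omega_K(G)$ for every admissible set $G$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Every form $F$ is positive definite on some rational hyperplane. After a change of variables in $GL_n(\Z)$, which preserves $\kappa$, it therefore defines an ellipsoid $K$. Since $\Omega(K)/|K|^{m/n}$ is the same for all ellipsoids, Proposition \ref{p:ac} gives $c_d<\infty$. These ellipsoids also show that the constant cannot be lowered.

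By the theorems of Egorov and Lusin, every Borel subset of $V_+$ is exhausted, up to a null set, by an increasing sequence of admissible sets. The two propositions thus give $\mu\le c_d\,\Omega_K$ in every chart. The masses of $\mu_Q$ are bounded, so \eqref{e:main} follows by weak* compactness.
\end{proof}

Corollary \ref{c:area} follows from \eqref{e:main}, Theorem \ref{t:const}(1), and the affine isoperimetric inequality $\Omega(K)\le2\pi^{2/3}|K|^{1/3}$, which is an equality for ellipses \cite[\S10.5]{Sc}. Note that $6x^2+y^2-qy$ is equivalent to $6z^2-qw$.

\section{Extreme rays of lattice cones}\label{s:cones}

The next proof combines the induction over facets from \cite{An,KS} with duality. In this lemma $n\ge2$ is arbitrary and $m=n-2$.

\begin{lemma}\label{l:cone}
Let $\Lambda\subset\R^n$ be a unimodular lattice, and let $B$ be a symmetric convex body containing $n$ independent vectors of $\Lambda$. A pointed cone generated by vectors of $\Lambda\cap B$ has $O_n(|B|^{m/n})$ extreme rays.
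\end{lemma}

\begin{proof}
The case $n=2$ is trivial, so let $n\ge3$. Adjoining vectors of $\Lambda\cap B$ that are independent modulo the span of the cone, we may assume that the cone has full dimension. By John's theorem we may assume that $B$ is a ball, of radius $R$ say.

For $k\ge n$, let $\gamma_k$ be the supremum of $l/R^m$ over all such lattices, radii and cones with $l\le k$ extreme rays. Hadamard's inequality gives $R\ge1$, so $\gamma_k$ is finite. We must bound it independently of $k$.

Fix one such cone. The primitive inner normals to its facets, taken in the dual lattice $\Lambda^*$, generate the extreme rays of the dual cone. Let $R_0$ be the least number such that the normals of length at most $R_0$ span $\R^n$. The normals of length less than $R_0$ lie in a hyperplane $\Pi$. The normals to the facets containing an extreme ray $\R_+v$ span $v^\perp$, and $v^\perp=\Pi$ for at most one ray. Hence there are distinct facets $\Phi_1,\dots,\Phi_t$, with $t\le l$, which together contain at least $l-1$ extreme rays, and whose normals satisfy
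\[
R_0\le|\xi_1|\le\dots\le|\xi_t|.
\]
Among all normals of length at most $|\xi_j|$, we can choose $\max(j,n)\le k$ that span $\R^n$. They generate a pointed cone in which each of them is extreme. Therefore
\begin{equation}\label{e:dual}
j\le\gamma_k|\xi_j|^m.
\end{equation}

Let $S_j$ be the $(n-1)$-dimensional volume of $\Phi_j\cap B$. By monotonicity of surface area, $\sum S_j\ll R^{n-1}$. The lattice $\Lambda\cap\xi_j^\perp$ has covolume $|\xi_j|$, and $\Phi_j\cap B$ contains $n-1$ independent vectors of it. So $S_j/|\xi_j|\gg1$. The difference body of $\Phi_j\cap B$ has volume $O(S_j)$. By induction, the number of extreme rays of $\Phi_j$ is
\[
\ll(S_j/|\xi_j|)^{(n-3)/(n-1)}\ll(S_j/|\xi_j|)^{m/n}.
\]
Using \eqref{e:dual} and H\"older's inequality, we get
\begin{align*}
l\ll\sum_{j\le t}S_j^{m/n}(\gamma_k/j)^{1/n}
&\le\gamma_k^{1/n}\Big(\sum_jS_j\Big)^{m/n}\Big(\sum_{j\le l}j^{-1/2}\Big)^{2/n}\\
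&\ll\gamma_k^{1/n}R^{m(n-1)/n}\,l^{1/n}.
\end{align*}
Thus $l/R^m\ll\gamma_k^{1/(n-1)}$. Taking the supremum gives $\gamma_k\ll\gamma_k^{1/(n-1)}$, and so $\gamma_k\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ac}]
Let $C\subset\R^d$ be a convex body. Each point $x\in C$ counted by $N_K(Q)$ gives an integer vector $q(1,x)$, and these vectors generate distinct extreme rays of a pointed cone. They lie in the difference body of the pyramid $\{q(1,x):0\le q\le Q,\ x\in C\}$. This body has volume $O(Q^n|C|)$, and it contains $n$ independent integer vectors when $Q$ is large. Lemma \ref{l:cone} with $C=K$ proves the first assertion. Applied to small neighborhoods of any compact convex set $C$, it gives
\begin{equation}\label{e:convex}
\mu(C)\ll_d|C|^{m/n}.
\end{equation}

Now work in a chart, and put $e_\rho(x)=\avg_{B(x,2\rho)}f-f(x)\ge0$. If $\ell$ is an affine function supporting $f$ at $x$, Jensen's inequality gives $0\le f-\ell\le2^me_\rho(x)$ on $B(x,\rho)$. By \eqref{e:convex},
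\[
\mu(B(x,\rho))\ll(\rho^me_\rho(x))^{m/n}.
\]
For $\chi\in C_c^\infty(V)$, moving the average onto $\chi$ shows that $\int e_\rho\chi=O(\rho^2)$. Hence for compact $E\subset V$ and small $\rho$, H\"older's inequality gives
\[
\mu(E)\ll\rho^{-m}\int_{E^\rho}\mu(B(x,\rho))\,dx\ll\int_{E^\rho}(e_\rho/\rho^2)^{m/n}dx\ll_{f,E}|E^\rho|^{2/n}.
\]
If $|E|=0$, the right side tends to $0$ with $\rho$. So $\mu$ is absolutely continuous.

Suppose next that \eqref{e:taylor} holds at $x$ with $A(x)$ singular. Take a cube of side $\rho$ centered at $x$, with an edge parallel to a vector in $\ker A(x)$. Cut it into $k^{m-1}$ columns of width $\rho/k$ parallel to that edge. On each column $f$ is within $O_x(\rho^2/k^2)+o(\rho^2)$ of an affine function. For fixed $k$ and small $\rho$, \eqref{e:convex} bounds the $\mu$-measure of the cube by
\[
O_x\big(k^{m-1}(\rho^nk^{-m-1})^{m/n}\big)=O_x(\rho^mk^{-2/n}).
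\]
Since $k$ is arbitrary, the density of $\mu$ at $x$ is zero. Thus $\mu(V\setminus V_+)=0$.
\end{proof}

\section{Margulis' height function}\label{s:height}

Until the end of Section \ref{s:proof}, fix a chart and a nonempty admissible set $G$. For $x\in G$ put
\[
J(x)=(\det A(x))^{1/n},\qquad M(x)=(A(x)/J(x))^{1/2}.
\]
Then $\det M=J$, and $d\Omega_K=J\,dx$ on $G$. Define $g(x)\in SL_n(\R)$ by
\[
g(x)(q,z,w)=\Big(q,\ M(x)(z-qx),\ \frac{w-qf(x)-\nabla f(x)\cdot(z-qx)}{J(x)}\Big),
\]
and put $\Lambda(x,Q)=a_Qg(x)\Z^n$. Let $\nu_Q$ be the image of $\Omega_K|_G$ under $x\mapsto\Lambda(x,Q)$.

\begin{lemma}\label{l:frame}
Fix $R>0$. Let $x\in G$, $|y-x|\le R/Q$ and $s=QM(x)(y-x)$. The following hold uniformly as $Q\to\infty$.
\begin{enumerate}
\item $a_Qg(x)(1,y,f(y))=Q^{-1}(1,\ s,\ \tfrac12|s|^2+o(1))$.
\item If $y\in G$, then $a_Qg(y)=h\,u(-s)\,a_Qg(x)$ with $h=I+o(1)$.
\end{enumerate}
\end{lemma}

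\begin{proof}
Part (1) restates \eqref{e:taylor}. For (2), the Taylor polynomials at $x$ and $y$ differ by $o(|y-x|^2)$ on $B(x,|y-x|)$. Hence
\[
\nabla f(y)-\nabla f(x)=A(x)(y-x)+o(|y-x|).
\]
The matrix $g(y)g(x)^{-1}$ is block lower triangular, and its diagonal blocks tend to the identity. Its $(2,1)$, $(3,2)$ and $(3,1)$ blocks are
\begin{gather*}
-M(y)(y-x),\qquad-\frac{(\nabla f(y)-\nabla f(x))^tM(x)^{-1}}{J(y)},\\
\frac{f(x)-f(y)-\nabla f(y)\cdot(x-y)}{J(y)}.
\end{gather*}
Conjugation by $a_Q$ multiplies them by $Q$, $Q$ and $Q^2$. The results are $-s$, $-s^t$ and $|s|^2/2$, up to $o(1)$.
\end{proof}

For $\Lambda\in X$, let $\alpha_k(\Lambda)$ be the reciprocal of the least covolume of a rank $k$ subgroup of $\Lambda$, with $\alpha_0=\alpha_n=1$. The following construction comes from \cite[\S5]{EMM}; see also \cite{Shi}. We include the proof for our group $U$.

\begin{lemma}\label{l:margulis}
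Let $R,\epsilon>0$. There are an integer $T\ge2$ and positive constants $\lambda_k,b$ such that $\beta=\sum_{0<k<n}\lambda_k\alpha_k^{1/4}$ satisfies
\[
\avg_{|s|\le R}\beta(a_Tu(s)\Lambda)\le\epsilon\beta(\Lambda)+b\qquad(\Lambda\in X).
\]
\end{lemma}

\begin{proof}
Let $e_0,e_d$ be the first and last basis vectors of $\R^n$, and let $0<k<n$. Write $v\in\bigwedge^k\R^n$ as
\[
v=e_0\wedge v_1+v_2+e_0\wedge e_d\wedge v_3+e_d\wedge v_4,\qquad v_i\in\textstyle\bigwedge\R^m.
\]
The map $a_T$ multiplies the subspace $e_d\wedge\bigwedge^{k-1}\R^m$ by $T$. The component of $u(s)v$ in this subspace is $e_d\wedge P_v(s)$, where
\[
P_v(s)=v_4+(\iota_sv_2-s\wedge v_3)+(\tfrac12|s|^2v_1-s\wedge\iota_sv_1)
\]
and $\iota_s$ denotes contraction with $s$.

Suppose that $P_v\equiv0$. Then $v_4=0$. Also $v_1=0$, because $s\wedge\iota_s$ is a projection when $|s|=1$. The vectors $\iota_sv_2$ and $s\wedge v_3$ are orthogonal, so both vanish for all $s$. Since $v_2$ has positive degree and $v_3$ has degree less than $m$, we get $v=0$.

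It follows that $\sup_{|s|\le R}|P_v(s)|\gg_R|v|$. A polynomial of degree at most two is smaller than $\delta$ times its supremum on a proportion $O(\delta^{1/2})$ of a ball \cite{BG}. Therefore
\begin{equation}\label{e:rep}
\avg_{|s|\le R}|a_Tu(s)v|^{-1/4}\le\tfrac12\epsilon\,|v|^{-1/4}
\end{equation}
for all $v\ne0$, once $T$ is large. Fix such a $T$, and let $C$ bound the norms of $(a_Tu(s))^{\pm1}$, $|s|\le R$, on all exterior powers.

If only one primitive rank $k$ subgroup of $\Lambda$ has covolume at most $C^2/\alpha_k(\Lambda)$, then it realizes $\alpha_k(a_Tu(s)\Lambda)$ for every $|s|\le R$, and \eqref{e:rep} applies. Otherwise there are two such subgroups. The product of the covolumes of their intersection and their sum is at most the product of their own covolumes. Hence $\alpha_k\le C(\alpha_{k-j}\alpha_{k+j})^{1/2}$ for some $j\ge1$. In both cases
\[
\avg_{|s|\le R}\alpha_k^{1/4}(a_Tu(s)\Lambda)\le\tfrac12\epsilon\,\alpha_k^{1/4}(\Lambda)+C^{1/2}\max_{j\ge1}(\alpha_{k-j}\alpha_{k+j})^{1/8}(\Lambda).
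\]
Take $\lambda_k=\delta^{k(n-k)}$ with $0<\delta<1$, so that $\lambda_k=\delta^{j^2}(\lambda_{k-j}\lambda_{k+j})^{1/2}$. After multiplication by $\lambda_k$, the last term is at most $\delta C^{1/2}(\beta(\Lambda)+1)$. Summing over $k$ and taking $\delta$ small proves the lemma.
\end{proof}

The function $\beta$ is continuous, and it is proper by Mahler's criterion. For $h$ in a compact set we have $\beta(h\Lambda)\ll\beta(\Lambda)$, with a constant independent of the $\lambda_k$.

\begin{proposition}\label{p:tight}
For a suitable $\beta$ as above, $\limsup_{Q\to\infty}\int\beta\,d\nu_Q<\infty$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:margulis} with $R=\sqrt m\max_G\|M\|$ and with $\epsilon$ to be chosen. For each cube $S$ of the standard grid of mesh $T^{-j}$ that meets $G$, pick $x_S\in S\cap G$. Put
\[
\Lambda_S=\Lambda(x_S,T^j),\qquad I_j=\sum_S|S|\,\beta(\Lambda_S).
\]
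For $y\in S$, the vector $s(y)=T^jM(x_S)(y-x_S)$ has length at most $R$. Let $S'\subset S$ be a cube of the next generation that meets $G$, and let $y\in S'$. By Lemma \ref{l:frame}(2),
\[
\Lambda_{S'}=(a_Tha_T^{-1})\;u\big(T(s(y)-s(x_{S'}))\big)\;a_Tu(-s(y))\Lambda_S .
\]
If $j$ is large in terms of $T$, the first two factors lie in a compact set depending only on $R$. Integrating over $y\in S'$ and summing over $S'$, we obtain
\[
\sum_{S'\subset S}|S'|\,\beta(\Lambda_{S'})\le C|S|\avg_{|s|\le R}\beta(a_Tu(s)\Lambda_S),
\]
where $C$ depends only on $f$ and $G$. Take $\epsilon=1/(2C)$. Then $I_{j+1}\le I_j/2+O(1)$ for large $j$, so $I_j$ is bounded.

Finally, if $T^j\le Q<T^{j+1}$ and $x\in S\cap G$, then $\Lambda(x,Q)$ differs from $\Lambda_S$ by a bounded group element. Hence $\int\beta\,d\nu_Q\ll I_j$.
\end{proof}

\section{Unipotent invariance}\label{s:inv}

Let $\nu$ be a weak limit of $\nu_Q$ along a sequence $Q\to\infty$. By Proposition \ref{p:tight}, such limits exist and have mass $\Omega_K(G)$. For fixed $L\ge1$, the measure $a_L^{-1}\nu$ is the limit of $\nu_{Q/L}$. The same proposition therefore shows that the family $\{a_L^{-1}\nu\}_{L\ge1}$ is tight.

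\begin{lemma}\label{l:inv}
The measure $\nu$ is $U$-invariant.
\end{lemma}

\begin{proof}
Fix $s\in\R^m$, $\phi\in C_c(X)$ and $\eta>0$. Partition $G$ into finitely many Borel sets $G_i$ on which $\|M(x)M_i^{-1}-I\|\le\eta$, for constant matrices $M_i$. Put $z_i=M_i^{-1}s/Q$.

Translation by $z_i$ changes $1_{G_i}J$ by $o(1)$ in $L^1$. When $x$ and $x+z_i$ both lie in $G_i$, Lemma \ref{l:frame}(2) shows that $\Lambda(x+z_i,Q)$ differs from $u(-s)\Lambda(x,Q)$ by an element $I+O(\eta)+o(1)$. Since $\phi$ is uniformly continuous, letting $Q\to\infty$ and then $\eta\to0$ gives $\int\phi(u(-s)\Lambda)\,d\nu=\int\phi\,d\nu$.
\end{proof}

\begin{proposition}\label{p:mean}
For every $R>0$, we have $\int Z_R\,d\nu\le c_d\,b_mR^m\,\nu(X)$.
\end{proposition}

\begin{proof}
We treat $Y=X\setminus\bigcup_DX_D$ and the sets $X_D$ separately.

\textbf{The set $Y$.} Let $\Lambda\in Y$. The space of quadratic forms vanishing on $\Lambda\cap\{F_0=0\}$ is spanned by forms that are rational on $\Lambda$. It contains $F_0$, so it also contains some $F$ that is not proportional to $F_0$. The polynomial $P(s)=F(1,s,|s|^2/2)$ is then nonzero.

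If $Z_R(u(-s)\Lambda)>0$, then $s$ lies within distance $R$ of the zero set of $P$. Such points have density zero in $\R^m$. Indeed, those in $B(0,L)$, rescaled by $1/L$, accumulate only on the zero set of the top homogeneous part of $P$. Averaging over $|s|\le L$, and using Lemma \ref{l:inv} and bounded convergence, we get $\nu(Y\cap\{Z_R>0\})=0$.

\textbf{The sets $X_D$.} Each $X_D$ is closed. If $\Lambda,h\Lambda\in X_D$ and $h$ is close enough to $I$, then $h$ preserves $F_0$, because two sufficiently close integral forms are equal. Given $\eta>0$, every $F_0$-preserving $h$ near $I$ satisfies $h^{-1}W_1\subset(1+\eta)W_{1+\eta}$. A finite covering and \eqref{e:XD} therefore give, for each compact $\mathcal K\subset X$,
\begin{equation}\label{e:unif}
\sup_{\Lambda\in\mathcal K\cap X_D}\#(\Lambda_\prim\cap LW_1)\le(c_d\,b_m+o(1))L^m .
\end{equation}

Since $W_L=a_L(LW_1)$, double counting shows that
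\[
\avg_{|s|\le L-R}Z_R(u(s)\Lambda)\le\Big(\frac R{L-R}\Big)^m\#\big((a_L^{-1}\Lambda)_\prim\cap LW_1\big).
\]
Use \eqref{e:unif} when $a_L^{-1}\Lambda\in\mathcal K$, and let $L\to\infty$. By Lemma \ref{l:inv}, for every $t>0$,
\[
\int_{X_D}\min(Z_R,t)\,d\nu\le c_d\,b_mR^m\nu(X_D)+t\sup_{L\ge1}(a_L^{-1}\nu)(X\setminus\mathcal K).
\]
By tightness, the last term tends to $0$ as $\mathcal K$ exhausts $X$. Now let $t\to\infty$ and sum over $D$.
\end{proof}

\section{Proof of Proposition \ref{p:key}}\label{s:proof}

Pass to a sequence $Q\to\infty$ along which $\mu_Q\to\mu$ and $\nu_Q\to\nu$. Fix small $\epsilon,\rho>0$ and then a large $L$. Implied constants in this section depend only on $f$ and $G$.

Let $\mathcal P_Q$ be the set of $y\in G^\rho$ such that $(y,f(y))$ is counted by $N_K(Q)$. Since $G^\rho$ is open,
\begin{equation}\label{e:start}
\mu(G)\le\liminf Q^{-m}\#\mathcal P_Q.
\end{equation}
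Let $\mathcal K_L\subset X$ be the compact set of lattices having $n$ independent vectors of length at most $L$. Put
\[
G_Q=\{x\in G:\Lambda(x,Q/L)\in\mathcal K_L\}.
\]
By Proposition \ref{p:tight}, $|G\setminus G_Q|\le\delta(L)$ for large $Q$, where $\delta(L)\to0$ as $L\to\infty$. Since $\inf_{x\in G}|G\cap B(x,\rho)|>0$, we may take $L$ so large that every point of $G$ is within $\rho$ of $G_Q$.

We claim that
\begin{equation}\label{e:ball}
\#(\mathcal P_Q\cap B(x,t))\ll(Qt)^m\qquad(x\in G_Q,\ L/Q\le t\le8\rho).
\end{equation}
By \eqref{e:taylor}, $a_Qg(x)$ maps the primitive vectors $q(1,y,f(y))$ in question into the box
\[
\{(q,z,w):|q|\le1,\ |z|\le CQt,\ |w|\le(CQt)^2\},\qquad1\le C\ll1.
\]
This box has volume $O((Qt)^n)$. It contains the image under $a_L$ of the ball of radius $L$, and hence $n$ independent vectors of $\Lambda(x,Q)$. Lemma \ref{l:cone} proves \eqref{e:ball}.

Call $y\in\mathcal P_Q$ \textbf{regular} if $|B(y,L/Q)\setminus G_Q|\le\epsilon|B(y,L/Q)|$.

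\textbf{Irregular points.} For an irregular $y$, put
\[
t(y)=\max(L/Q,\ \operatorname{dist}(y,G_Q))\le2\rho.
\]
At least a proportion $\epsilon$ of $B(y,t(y))$ lies in $G^{3\rho}\setminus G_Q$. By Vitali's lemma there are disjoint balls $B(y_i,t(y_i))$ whose triples cover all irregular points. Each triple lies in a ball of radius $4t(y_i)$ centered in $G_Q$. By \eqref{e:ball}, the number of irregular points is
\begin{equation}\label{e:irr}
\ll Q^m\sum_it(y_i)^m\ll Q^m\epsilon^{-1}\big(|G^{3\rho}\setminus G|+\delta(L)\big).
\end{equation}

\textbf{Regular points.} Let $R=L/\max_G\|M^{-1}\|$. Given a regular $y$, pick $x_0\in G_Q\cap B(y,L/Q)$. The ellipsoid $\{x:|QM(x_0)(y-x)|<R\}$ lies in $B(y,L/Q)$. Its volume is $b_mR^mQ^{-m}/J(x_0)$, which is comparable to that of the ball. By uniform continuity of $M$ on $G$,
\begin{equation}\label{e:cover}
\Omega_K\{x\in G_Q:|QM(x)(y-x)|\le R\}\ge(1-O(\epsilon)-o(1))\,b_mR^mQ^{-m}.
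\end{equation}

Let $Z_{R,\eta}(\Lambda)$ count the primitive vectors in the closed $\eta$-neighborhood of $W_R$. By Lemma \ref{l:frame}(1), for large $Q$ and each $x\in G$, at most $Z_{R,\eta}(\Lambda(x,Q))$ points $y\in\mathcal P_Q$ satisfy $|QM(x)(y-x)|\le R$. So the sum of the left side of \eqref{e:cover} over regular $y$ is at most
\[
\int1_{a_L\mathcal K_L}\,Z_{R,\eta}\,d\nu_Q .
\]
The integrand is bounded and upper semicontinuous, and $Z_{R,\eta}$ decreases to $Z_R$ as $\eta\to0$. The upper limit of our sum is therefore at most $\int Z_R\,d\nu$.

Combining this with Proposition \ref{p:mean} and with \eqref{e:start}, \eqref{e:irr} and \eqref{e:cover}, we obtain
\[
\mu(G)\le\frac{c_d\,\Omega_K(G)}{1-O(\epsilon)}+O\Big(\frac{|G^{3\rho}\setminus G|+\delta(L)}\epsilon\Big).
\]
Let $L\to\infty$, then $\rho\to0$, and finally $\epsilon\to0$. \qed

\section{Local densities and proof of Theorem \ref{t:const}}\label{s:const}

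Let $F$ be a nondegenerate quadratic form on $\Z_p^n$, with Hessian determinant $\pm D$. The density $\sigma_p(F)$ is the Leray measure of its zero set in $\Z_p^n$, which is finite since $n\ge3$. The quantity
\[
\psi_p(F)=|D|_p^{1/n}\sigma_p(F)
\]
is unchanged when $F$ is multiplied by a scalar. For a form over $\Z$,
\begin{equation}\label{e:euler}
m\,\kappa(F)=\epsilon_d\prod_p(1-p^{-m})\psi_p(F).
\end{equation}

Scale $F$ to be integral and nonzero modulo $p$. The singular zeros of $F$ in $\mathbb F_p^n$ form a subspace, of codimension $r\ge1$ say. Let $F'$ be the restriction of $F$ to the preimage of this subspace, a sublattice of index $p^r$. The number of nonsingular zeros is $\tau p^{n-1}$, where the standard count on a quadric over $\mathbb F_p$ gives
\[
\tau=\begin{cases}1-p^{1-r}&\text{if $r$ is odd},\\(1\mp p^{-r/2})(1\pm p^{1-r/2})&\text{if $r$ is even}.\end{cases}
\]
The upper signs occur in the split case. By Hensel's lemma, $\sigma_p(F)=\tau+p^{-r}\sigma_p(F')$. Equivalently,
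\begin{equation}\label{e:rec}
\psi_p(F)=|D|_p^{1/n}\tau+p^{-rm/n}\psi_p(F').
\end{equation}
When \eqref{e:rec} is iterated, the remainder tends to zero. Indeed, it is a fixed multiple of the Leray measure of the current sublattice. The sublattices decrease to a module of rank less than $n$, which meets the cone in a null set.

\begin{proof}[Proof of Theorem \ref{t:const}(1)]
Here $n=3$. If $\tau=0$, then $\psi_p(F)\le\psi_p(F')$. To maximize $\psi_p$, it therefore suffices to consider forms with a nonsingular zero modulo $p$. Such a zero lifts and splits off a hyperbolic plane, so $F\cong xy+cz^2$ with $c\in\Z_p$.

The distribution of $xy$ has density $(1-1/p)(1+v_p(t))$ at $t$, where $v_p$ is the $p$-adic valuation. Writing $e=v_p(c)$ and integrating over $z$, we find
\[
\psi_p(F)=|2|_p^{1/3}\,p^{-e/3}\big(1+\tfrac1p+e(1-\tfrac1p)\big).
\]
The ratio of the values at $e+1$ and $e$ decreases with $e$. At $e=0$ it equals $2p^{2/3}/(p+1)$, which exceeds $1$ exactly for $p=2,3$. At $e=1$ it equals $(3p-1)/(2p^{4/3})<1$.

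The maximum is thus at $e=1$ for $p=2,3$, and at $e=0$ for all other primes. The form $6z^2-qw$ attains all these maxima. It has $D=12$ and
\[
\mathfrak S=\frac12\cdot1\cdot\frac43\prod_{p\ge5}(1-p^{-2})=\frac6{\pi^2}.
\]
Hence $c_2=6/(12^{1/3}\pi^2)=18^{1/3}/\pi^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:const}(2)]
Now $n\ge9$. Put $e_p=1$ if $p=2$ and $n$ is odd, and $e_p=0$ otherwise. We claim that
\begin{equation}\label{e:val}
v_p(D)\ge n-r+e_p .
\end{equation}
The Hessian has rank at most $r$ modulo $p$, which settles the case $e_p=0$. Suppose $e_p=1$. The Hessian is alternating modulo $2$, so for odd $r$ its rank is at most $r-1$. For even $r$, the form is the orthogonal sum of a unimodular form of rank $r$ and twice an integral form of odd rank $n-r$. An integral form of odd rank has even Hessian determinant, and \eqref{e:val} follows.

Next we show that
\begin{equation}\label{e:theta}
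\theta:=p^{(r-n)/n}\tau+p^{-rm/n}\le1\qquad(r<n).
\end{equation}
For $r=1,2,3$, the quantity $\theta$ is at most
\[
p^{-7/9},\qquad2(1-\tfrac1p)p^{-7/9}+p^{-14/9},\qquad p^{-2/3}+p^{-7/3}
\]
respectively, and each of these is less than $0.93$. For $4\le r\le n-1$ we have
\[
\theta\le h(r):=p^{(r-n)/n}\big(1+(p-1)p^{-r/2}\big)+p^{-rm/n}.
\]
The function $h$ is convex in $r$, so it is enough to check the endpoints:
\begin{gather*}
h(4)\le\tfrac54\cdot2^{-5/9}+2^{-28/9}<0.97,\\
h(n-1)\le2^{-1/n}(1+2^{-(n-1)/2})+2^{-(n-1)(n-2)/n}<1.
\end{gather*}
The last expression equals $0.997\ldots$ for $n=9$. For $n\ge10$, use $1-2^{-1/n}>0.66/n>2^{-(n-1)/2}+2^{3-n}$. This proves \eqref{e:theta}.

Let $\tau_p^+$ be the value of $\tau$ for $r=n$, taking the upper signs if $n$ is even. Put
\[
\psi_p^+=p^{-e_p/n}\,\frac{\tau_p^+}{1-p^{-m}}\ \ge\ p^{-e_p/n}.
\]
By \eqref{e:val} and \eqref{e:theta}, we have $|D|_p^{1/n}\tau\le(1-p^{-rm/n})\psi_p^+$ for $r<n$. For $r=n$ the same inequality follows from the definition of $\psi_p^+$. Iterating \eqref{e:rec} gives $\psi_p(F)\le\psi_p^+$. By \eqref{e:euler},
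\[
m\,c_d\le2^{-e_2/n}\prod_p\tau_p^+,
\]
which is the stated bound.

If $m\equiv\pm1\pmod8$, then $D(F_*)=2$. If $m\equiv0\pmod 8$, then $D(F_*)=1$ and $F_*$ is split modulo every prime. In both cases $r=n$ and $\psi_p(F_*)=\psi_p^+$ for every $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:const}(3)]
For $m\equiv0,\dots,7\pmod8$, the determinant $D_*=D(F_*)$ equals $1,2,3,4,4,4,3,2$. We use the fact that a form with $D(F)\le D_*$ is equivalent to $F_*$. This follows from Milgram's formula, applied to the discriminant forms of order at most $4$, and the uniqueness theorem \cite[Corollary 1.13.3]{Ni}.

Let $n$ be large. Whenever $r\ge n-2$, \eqref{e:rec} and the bound $\psi_p\le\psi_p^+$ give
\begin{equation}\label{e:near}
\psi_p(F)=|D|_p^{1/n}+O(p^{-n/3}).
\end{equation}
This applies to $F_*$ at every prime, so $m\kappa(F_*)=D_*^{-1/n}(1+O(2^{-n/3}))$.

Suppose that $\kappa(F)\ge\kappa(F_*)$. Since $\prod\tau_p^+=1+O(2^{-n/3})$, every prime satisfies
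\[
\psi_p(F)/\psi_p^+\ge4^{-1/n}+O(2^{-n/3}).
\]
On the other hand, \eqref{e:rec} gives $\psi_p(F)/\psi_p^+\le\theta$. If $r\le n-3$, then
\[
\theta\le\max(0.97,h(n-3))\le8^{-1/n}+O(2^{-n/3}),
\]
which is impossible. So \eqref{e:near} holds at every prime, with $\psi_p(F)$ close to $1$. Hence $m\kappa(F)=D(F)^{-1/n}(1+O(2^{-n/3}))$. For large $n$ this forces $D(F)\le D_*$, so $F$ is equivalent to $F_*$.
\end{proof}

\section{Transcendental extremal hypersurfaces}\label{s:flex}

\begin{lemma}\label{l:patch}
Let $V\subset\R^m$ be bounded and open, and let $f$ be smooth near $\overline V$ with positive definite Hessian. Let $F$ be a form and $\eta>0$. Then there are $\phi\in C_c^\infty(V)$ with $\|\phi\|_{C^2}<\eta$, and finitely many disjoint closed balls in $V$ of total measure greater than $|V|-\eta$, with the following property. Over each ball, the graph of $f+\phi$ lies on the quadric of a form equivalent to $F$ under $GL_n(\Z)$.
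\end{lemma}

\begin{proof}
By Moore's ergodicity theorem, almost every lattice has an $a_Q$-trajectory that accumulates on all of $X$ as $Q\to\infty$. This property is unchanged by a block upper triangular matrix $h$, since $a_Qha_Q^{-1}$ converges. It therefore holds for the image of $\Z^n$ under
\[
(q,z,w)\mapsto(q,\ z-qx,\ w-qt-\xi\cdot(z-qx))
\]
for almost every $(x,t,\xi)\in\R^m\times\R\times\R^m$. Up to a block diagonal factor, $g(x)$ is this map with $t=f(x)$ and $\xi=\nabla f(x)$.

By Fubini's theorem, for almost every affine function $\ell$, the lattices $\Lambda(x,Q)$ attached to $f+\ell$ accumulate on all of $X$ for almost every $x$. Add a very small such $\ell$, multiplied by a cutoff, to $f$. We may then assume that $f$ itself has this property on an open set $V'\subset V$ with $|V\setminus V'|<\eta/2$.

Choose $\Lambda_F\in X$ on which $F_0$ is proportional to $F$ in some basis. For almost every $x\in V'$ there are $Q\to\infty$ and $h\to I$ with $h\Lambda(x,Q)=\Lambda_F$. Then $F_0\circ ha_Qg(x)$ is proportional to a form equivalent to $F$.

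In the affine coordinates defined by $a_Qg(x)$, both the graph of $f$ and a sheet of this quadric converge to the graph of $|s|^2/2$, in $C^2$ on bounded sets. So over $B(x,1/Q)$ the sheet is the graph of a function $\tilde f$ with
\[
D^j(\tilde f-f)=o(Q^{j-2}),\qquad j=0,1,2.
\]
Fix a smooth cutoff $\chi$ supported in the unit ball and equal to $1$ on a concentric ball of nearly the same volume. The function $\chi(Q(\cdot-x))(\tilde f-f)$ has $C^2$ norm $o(1)$. The balls for which this norm is less than $\eta/2$ form a Vitali cover of almost all of $V'$. Choose finitely many disjoint ones covering nearly all of $V'$, and add the corresponding functions to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flex}]
Up to a null set, the given hypersurface is a finite disjoint union of graphs as in Lemma \ref{l:patch}, over coordinate hyperplanes. We perturb all of them simultaneously, and describe the construction for one. Each perturbation is smooth, compactly supported in $V$, and as small in $C^2$ as we please. Choose forms $F_k$ with $\kappa(F_k)\to c_d$. Stage $k$ has two steps.

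First apply Lemma \ref{l:patch} with $F_k$ and some $\eta\le2^{-k}$. By \eqref{e:graph}, for a sufficiently large $Q_k\ge k$ the new graph has at least
\[
\Big(c_d\int_V(\det D^2f)^{1/n}dx-o(1)\Big)Q_k^m
\]
rational points of denominator at most $Q_k$, where $o(1)$ refers to $k\to\infty$. Delete the projections of these finitely many points from $V$, so that later perturbations do not move them.

Next use polynomial approximation and a cutoff to make $f$ agree, outside a set of measure less than $2^{-k}$, with a polynomial plus a small nonzero multiple of $e^{x_1}$. For every nonzero polynomial $P$ we then have
\begin{equation}\label{e:null}
|\{x\in V:P(x,f(x))=0\}|<2^{-k}.
\end{equation}
The left side is upper semicontinuous in $(P,f)$ for uniform convergence, and the unit sphere of polynomials of degree at most $k$ is compact. If all later perturbations are small enough, \eqref{e:null} thus persists in the limit for every nonzero $P$ of degree at most $k$.

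Take the $C^2$ norms of the perturbations summable, with a small sum. The limit is a closed $C^2$ hypersurface of positive curvature, close to the given one. By \eqref{e:null} it meets every algebraic hypersurface in a null set. It bounds a strictly convex body $K$, and the first step of each stage gives $\liminf_kN_K(Q_k)/Q_k^m\ge c_d\,\Omega(K)$. Together with Theorem \ref{t:main}, this gives equality in \eqref{e:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} G. E. Andrews, \emph{A lower bound for the volume of strictly convex bodies with many boundary lattice points}, Trans. Amer. Math. Soc. \textbf{106} (1963), 270--279.

\bibitem{BP} I. B\'ar\'any and M. Prodromou, \emph{On maximal convex lattice polygons inscribed in a plane convex set}, Israel J. Math. \textbf{154} (2006), 337--360.

\bibitem{Be} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. \textbf{175} (2012), 187--235.

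\bibitem{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. \textbf{7} (1973), 345--356.

\bibitem{El} N. Elkies, \emph{Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction}, Lecture Notes in Comput. Sci. \textbf{1838}, Springer, 2000, 33--63.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem{FSU} K. Fr\k{a}czek, R. Shi and C. Ulcigrai, \emph{Genericity on curves and applications: pseudo-integrable billiards, Eaton lenses and gap distributions}, J. Mod. Dyn. \textbf{12} (2018), 55--122.

\bibitem{FMT} J. Franke, Yu. Manin and Y. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem{GPRS} N. Gravin, F. Petrov, S. Robins and D. Shiryaev, \emph{Convex curves and a Poisson imitation of lattices}, Mathematika \textbf{60} (2014), 139--152.

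\bibitem{HB} D. R. Heath-Brown, \emph{A new form of the circle method, and its application to quadratic forms}, J. Reine Angew. Math. \textbf{481} (1996), 149--206.

\bibitem{Hu} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. \textbf{169} (2020), 2045--2077.

\bibitem{Ja} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem{KS} S. V. Konyagin and K. A. Sevast'yanov, \emph{A bound, in terms of its volume, for the number of vertices of a convex polyhedron when the vertices have integer coordinates}, Funct. Anal. Appl. \textbf{18} (1984), 11--13.

\bibitem{Ni} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. \textbf{14} (1980), 103--167.

\bibitem{Pe1} F. V. Petrov, \emph{On the number of rational points on a strictly convex curve}, Funct. Anal. Appl. \textbf{40} (2006), 24--33.

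\bibitem{Pe2} F. V. Petrov, \emph{Estimates for the number of rational points on convex curves and surfaces}, J. Math. Sci. (N.Y.) \textbf{147} (2007), 7218--7226.

\bibitem{Pey} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem{Pi} J. Pila, \emph{Geometric postulation of a smooth function and the number of rational points}, Duke Math. J. \textbf{63} (1991), 449--463.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Sh} N. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. \textbf{177} (2009), 509--532.

\bibitem{Shi} R. Shi, \emph{Pointwise equidistribution for one parameter diagonalizable group action on homogeneous space}, Trans. Amer. Math. Soc. \textbf{373} (2020), 4189--4221.

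\bibitem{ST} R. Srivastava and N. Technau, \emph{Density of rational points near flat/rough hypersurfaces}, arXiv:2305.01047.

\bibitem{Zh} H. Zhang, \emph{Genericity on submanifolds and application to universal hitting time statistics}, arXiv preprint, 2021.

\end{thebibliography}

\end{document}
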